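# Langlands' spectral decomposition on the Harish-Chandra Schwartz space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every reductive group over a number field, we show that Langlands' isometry matches the decay of a function in the cusps with a one-sided decay of its spectral transform. This determines the image of the Harish-Chandra Schwartz space whenever the exponents of the residual spectrum satisfy a polynomial gap condition. Under that condition we reduce Lapid's conjecture on this space to a necessary and sufficient bound on one derivative of the rank-one intertwining operators. We prove the conjecture in full for $GL_n$.

## 1. Introduction

### Setting

Let $G$ be a connected reductive group over a number field $F$. Fix a minimal parabolic subgroup $P_0$ and an admissible maximal compact subgroup $K=K_\infty K_f$. Parabolic subgroups $P=M_PN_P$ and Levi subgroups are standard, and $G$ counts as a Levi subgroup. Put
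$$X=A_G^\infty G(F)\backslash G(\mathbb A).$$
We write $\mathfrak a_P$ for $\mathfrak a_P^G$, and $H(g)\in\mathfrak a_0$ for the Iwasawa projection. Statements about Schwartz spaces on $G(F)\backslash G(\mathbb A)=A_G^\infty\times X$ follow by tensoring with a Euclidean Schwartz space.

Fix an arbitrary open normal subgroup $J\subset K_f$. All functions are right $J$-invariant, and constants may depend on $J$.

Let $D=-\Omega_G+2\Omega_K=-\sum X_i^2$ be the usual Laplacian of $G_\infty$, and put $\|f\|_m=\|(1+D)^{m/2}f\|$. The invariant form defining $D$ gives a Euclidean structure on $\mathfrak a_0$. Let
$$\mathcal H_P=\big(\operatorname{Ind}_{P(\mathbb A)}^{G(\mathbb A)}L^2_{\rm disc}(A_P^\infty M_P(F)\backslash M_P(\mathbb A))\big)^J.$$
For $R\ge2$, let $\mathcal H_P(R)$ be the sum of the eigenspaces of $D$ in $\mathcal H_P$ with eigenvalue at most $R^2$. A superscript $L$ denotes the corresponding object for a Levi subgroup $L$.

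For $f\in C_c^\infty(X)$ and $\lambda\in i\mathfrak a_P^*$, define $\hat f_P(\lambda)$ by $\langle\hat f_P(\lambda),\varphi\rangle=\langle f,E(\varphi,\lambda)\rangle$.

**Spectral theorem** (Langlands [La, MW]). *With the usual normalizations, $f\mapsto(\hat f_P)$ extends to an isometry of $L^2(X)$ onto the space of families in $\bigoplus_PL^2(i\mathfrak a_P^*;\mathcal H_P)$ satisfying*
$$\hat f_{P'}(w\lambda)=M(w,\lambda)\hat f_P(\lambda),\qquad w\in W(\mathfrak a_P,\mathfrak a_{P'}).\tag{1}$$
*Its inverse is $f=\sum_Pn_P^{-1}\int E(\hat f_P(\lambda),\lambda)\,d\lambda$, where $n_P$ is the number of chambers in $\mathfrak a_P$.*

The main theorem of Delorme [De], together with [L1] and [BL], gives a new proof of this theorem.

Let $\sigma\ge1$ be a logarithmic height on $X$ (see §2). The Harish-Chandra Schwartz space $\mathcal C$ consists of the smooth $f$ with $\sigma^N\Theta f\in L^2(X)$ for all $N$ and all $\Theta\in U(\mathfrak g_\infty)$. To describe it spectrally, introduce the *profiles*
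$$u_P(Z)=\int_{i\mathfrak a_P^*}\hat f_P(\lambda)e^{\lambda(Z)}d\lambda,\qquad Z\in\mathfrak a_P.$$
Let $\mathcal S$ be the space of $f$ for which all $\|f\|_m$ and all $\||Z|^Nu_P\|_{L^2}$ are finite. Equivalently, every $\hat f_P$ is a Schwartz function with values in the smooth vectors of $\mathcal H_P$. By **Lapid's conjecture** [L2] we mean the assertion $\mathcal C=\mathcal S$.

### Previous results

- Franke [Fr, §5.3] proved that wave packets with fixed inducing data and smooth compactly supported amplitudes lie in $\mathcal C$. Delorme [De] gave another proof.
- Lapid [L2] proved the version of his conjecture for the part of the spectrum induced from cusp forms. He assumed additional hypotheses on $G$, which hold for $GL_n$.
- For $GL_n$, Chaudouard [Ch] extended Lapid's bounds for Eisenstein series near the unitary axis to residual inducing data. Boisseau [Bo] extended them to a neighbourhood of the positive chamber.

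I know of no earlier proof of the full conjecture for all $GL_n$. Nor do I know of a higher-rank description of $\mathcal C$ that avoids zero-free regions for $L$-functions, or hypotheses that replace them.

### New results

For a simple root $\alpha$, let $Q_\alpha$ be the corresponding maximal parabolic subgroup. Let $Y_\alpha$ be the fundamental coweight, and $\varpi_\alpha$ the fundamental weight scaled to length one. Put
$$h_P(Z)=\max\big(\{0\}\cup\{\varpi_\alpha(Z):Q_\alpha\supset P\}\big).$$
This function vanishes exactly on the cone spanned by the negative coroots. We compare the two tails
$$a_f(T)=\|f\|_{L^2(\sigma>T)},\qquad b_f(T)=\sum_P\|u_P\|_{L^2(h_P>T)}.$$

The *exponents* of an automorphic form $\Phi$ are the numbers $\xi$ such that $e^{t\xi}$ occurs in one of the exponential polynomials
$$t\mapsto e^{-t\rho(Y_\alpha)}\Phi_{Q_\alpha}(\exp(tY_\alpha)g).$$
Let $\varepsilon(R)$ be the largest $\varepsilon\le1$ such that all exponents of all forms in $\mathcal H^L_L(R)$, for all Levi subgroups $L$, have real part at most $-\varepsilon$. It is positive, by finite dimensionality and the square-integrability criterion [MW, I.4.11].

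Let $\Pi_R$ be the projection of $L^2(X)$ that projects each $\hat f_P(\lambda)$ onto $\mathcal H_P(R)$. It does not restrict $\lambda$.

**Theorem A.** *For every $G$ there are $c,A,m>0$ with the following property. For all smooth vectors $f\in L^2(X)$, all $R\ge2$ and all $T\ge1$,*
$$a_f(T)\ll b_f(cT)+\mathrm{Err},\qquad b_f(T)\ll a_f(cT)+\mathrm{Err},$$
*where*
$$\mathrm{Err}=\|f-\Pi_Rf\|+\big(R/\varepsilon(R)\big)^Ae^{-c\,\varepsilon(R)T}\|f\|_m.$$

Define $\mathcal S^+\supset\mathcal S$ in the same way as $\mathcal S$, with $h_P(Z)$ in place of $|Z|$. The spaces $\mathcal C,\mathcal S,\mathcal S^+$ are Fréchet spaces continuously embedded in $L^2(X)$. By the closed graph theorem, any equality between them is therefore topological. Consider the condition

**(Gap)** $\quad\varepsilon(R)\gg R^{-a}$ for some $a>0$.

**Theorem B.**

1. *For every $G$ and $R$, we have $\mathcal C\cap\operatorname{im}\Pi_R=\mathcal S^+\cap\operatorname{im}\Pi_R$.*
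2. *For every $G$, if $f\in\mathcal S^+$ and all $\hat f_P$ take cuspidal values, then $f\in\mathcal C$.*
3. *If (Gap) holds, then $\mathcal C=\mathcal S^+$.*

Part 2 gives one inclusion of the cuspidal version of Lapid's conjecture with no hypothesis on $G$.

For a maximal parabolic subgroup $P=Q_\alpha$, write $M(s)=M(w,s\varpi_\alpha)$ for its nontrivial intertwining operator.

**Theorem C.** *Assume (Gap). Lapid's conjecture holds for all Levi subgroups of $G$ if and only if, for every Levi subgroup $L$ and every maximal $P\subset L$, there is an $A$ with*
$$\big\|M'(s)|_{\mathcal H_P^L(R)}\big\|\ll(R+|s|)^A,\qquad s\in i\mathbb R,\ R\ge2.\tag{W}$$

**Theorem D.**

1. *Lapid's conjecture holds for $GL_n$ over every number field.*
2. *Granting Arthur's endoscopic classification, $\mathcal C=\mathcal S^+$ for all quasi-split symplectic and special orthogonal groups.*

Only D(2) uses Arthur's classification [Ar]. For its remaining inputs see [AGIKMS] and the recent preprint [HD]. We do not prove (Gap) for all $G$, or (W) for the classical groups.

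We use the spectral theorem as an input. Weak constant terms go back to Harish-Chandra, and their control by exponential polynomials follows [L1, De]. In rank one, the profile is the translation representation of Lax and Phillips [LP], and our use of Green's identity descends from the Maass–Selberg relation. The main new estimate is Proposition 5. It bounds discrete Eisenstein series in mean square in the closed positive chamber near the unitary axis, for every $G$.

## 2. Standard facts

**(F1) Reduction theory** ([MW, I.2], [Fr, §2]). For large $t_0$, the set
$$\mathfrak S=\{g\in A_G^\infty P_0(F)\backslash G(\mathbb A):\alpha(H(g))\ge-t_0\text{ for all simple }\alpha\}$$
maps onto $X$ with fibres of bounded size. We may take $\sigma$ smooth, with bounded derivatives of every positive order, and with $\sigma=|H|+O(1)$ on $\mathfrak S$.

Fix a compact neighbourhood $U$ of $1$ and put $\Xi(g)=\operatorname{vol}(gU)^{-1/2}$ on $X$. Then $\Xi\asymp e^{\rho(H)}$ on $\mathfrak S$. In particular, $\int_X\Xi^2e^{-\delta\sigma}\ll\delta^{-\dim\mathfrak a_0}$ for $0<\delta\le1$.

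Let $\mathfrak S_\alpha\subset\mathfrak S$ be the part where $\alpha(H)$ is largest among the simple roots. On $\mathfrak S_\alpha$, both $\alpha(H)$ and $\varpi_\alpha(H)$ are at least $c\sigma-C$. If there are no simple roots, then $X$ is compact and our theorems are immediate.

**(F2) Sobolev inequality** ([Be, Key Lemma] and elliptic regularity). For each $\Theta\in U(\mathfrak g_\infty)$ there is a $k$ with
$$|\Theta f(g)|\ll\Xi(g)\sum_{j\le k}\|D^jf\|_{L^2(gU)}.$$
Integration gives $\|\Theta f\|_{L^2(B)}\ll\sum_{j\le k}\|D^jf\|_{L^2(BU)}$ for $B\subset X$. The same holds with the weight $e^{-\delta\sigma}$, uniformly for $0\le\delta\le1$.

**(F3) Approximation by constant terms** ([MW, I.2.10]). Given $\eta\in\mathfrak a_0^*$ and $t>0$, there are finitely many $\Theta_i$ such that, for all smooth $\Phi$ on $X$,
$$\sup_{\mathfrak S}e^{-(\eta-t\alpha)(H)}|\Phi-\Phi_{Q_\alpha}|\ll\sum_i\sup_{\mathfrak S}e^{-\eta(H)}|\Theta_i\Phi|.$$

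**(F4) The discrete spectrum.** For $P\subset Q$ and $\varphi\in\mathcal H_P(R)$, the slices $\varphi^k(m)=e^{-\rho_Q(H(m))}\varphi(mk)$ lie in $\mathcal H^{M_Q}_{P\cap M_Q}(R)$. They satisfy $\int_K\|\varphi^k\|^2dk=\|\varphi\|^2$. Müller's polynomial bound for the discrete spectrum [Mü] gives $\dim\mathcal H_P(R)\ll R^A$.

Choose an orthonormal basis $\mathcal B_P(R)$ of $\mathcal H_P(R)$ consisting of eigenvectors of $D$ and of the centre of $U(\mathfrak m_{P,\infty})$. Write $\varphi_\lambda=e^{\lambda(H)}\varphi$. If $D\varphi=\Lambda_\varphi\varphi$, then $\varphi_\lambda$ and $E(\varphi,\lambda)$ have $D$-eigenvalue $\Lambda_\varphi-(\lambda,\lambda)$. The form here is complex bilinear.

**(F5) Eisenstein series** ([MW], [BL], [L1, Proposition 4]). The functions $E(\varphi,\lambda)$ and $M(w,\lambda)$ are meromorphic with hyperplane singularities, and they satisfy the usual functional equations. They are holomorphic on $i\mathfrak a_P^*$, where $M(w,\lambda):\mathcal H_P(R)\to\mathcal H_{P'}(R)$ is unitary. The wave packet map is $L^2$-bounded even on families not satisfying (1), since it factors through symmetrization.

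Each $M(w,\lambda)$ is a product of operators induced from rank-one operators $M(s_j)$ of Levi subgroups. Each $s_j$ is a positive multiple of $\lambda(\beta_j^\vee)$ for a root $\beta_j$ of $P$.

The constant terms are
$$E(\varphi,\lambda)_Q=\sum_wE^Q_{Q_w}\big(M(w,\lambda)\varphi_{P_w},w\lambda\big).\tag{2}$$
Here $w$ runs over the minimal representatives of $W_{M_Q}\backslash W/W_{M_P}$. The groups $P_w\subset P$ and $Q_w\subset Q$ have Levi factors $M_P\cap w^{-1}M_Qw$ and $M_Q\cap wM_Pw^{-1}$. Let $W(P;Q)$ be the set of such $w$ with $P_w=P$. We call $\lambda$ *generic* if $E$ and all terms of (2) are holomorphic at $\lambda$.

## 3. Uniform asymptotics

Fix $R$ and put
$$\varepsilon=\varepsilon(R),\qquad\delta=\kappa\varepsilon,\qquad\vartheta=\kappa'\delta.$$
The small constants $\kappa,\kappa'$ depend only on $G$ and are chosen below. We use the same $\varepsilon,\delta,\vartheta$ for all Levi subgroups. Given $V\ge R$, the symbol $\mathcal P$ denotes a quantity $C(V/\varepsilon)^A\ge1$, where $C$ and $A$ may change at each occurrence.

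Put $\mathcal N(\Phi)=\|e^{-\delta\sigma}\Phi\|_{L^2(X)}$. Call an automorphic form $\Phi$ *admissible* if:

- it has an infinitesimal character, and $D\Phi=\Lambda\Phi$ with $|\Lambda|\ll V^2$;
- $\mathcal N(\Phi)<\infty$;
- none of its exponents has real part in $(-2\varepsilon/3,-\varepsilon/3)$.

Let $\Phi_\alpha^+$ be the part of $\Phi_{Q_\alpha}$ with exponents of real part at least $-\varepsilon/3$.

**Lemma 1.** *If $\kappa$ is small enough, every admissible $\Phi$ satisfies*
$$|\Phi-\Phi_\alpha^+|\le\mathcal P\,\Xi e^{-4\delta\sigma}\mathcal N(\Phi)\quad\text{on }\mathfrak S_\alpha.$$

*Proof.* Write $Q=Q_\alpha$, $Y=Y_\alpha$ and $\mathcal N=\mathcal N(\Phi)$. By (F2), for each fixed $\Theta$,
$$|\Theta\Phi|\le\mathcal P\,\Xi e^{\delta\sigma}\mathcal N,\qquad\mathcal N(\Theta\Phi)\ll V^A\mathcal N.\tag{3}$$
Hence (F3) and (F1) give $|\Phi-\Phi_Q|\le\mathcal P\,\Xi e^{-\sigma}\mathcal N$ on $\mathfrak S_\alpha$. It remains to bound $\Phi_Q-\Phi_\alpha^+$.

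Let $p$ be the minimal polynomial of normalized left differentiation by $Y$ on $\Phi_Q$. Its roots are exponents of $\Phi$. The element $Y$ is integral over the image of the centre of $U(\mathfrak g_\infty)$ under the Harish-Chandra homomorphism. By (3), each fixed element of that centre acts on $\Phi$ by a scalar $O(V^A)$. Thus $p$ has degree at most some $n_0=n_0(G)$, and its roots are $O(V^A)$.

For $g\in\mathfrak S_\alpha$, put $t=\alpha(H(g))+t_0\ge0$ and $g_0=\exp(-tY)g$. Then $g_0\in\mathfrak S$ and $|H(g_0)|\ll\sigma(g)$. Set
$$h(\tau)=e^{-\tau\rho(Y)}\Phi_Q(\exp(\tau Y)g_0).$$
At a point $nmk$, left differentiation of $\Phi_Q$ by $Y$ equals right differentiation by $\operatorname{Ad}(k^{-1})Y$. So (3) gives
$$B:=\max_{j<n_0}|h^{(j)}(0)|\le\mathcal Pe^{\rho(H(g_0))+C\delta\sigma(g)}\mathcal N.$$

By the Laplace transform,
$$h(\tau)=\frac1{2\pi i}\oint e^{\tau z}\frac{q(z)}{p(z)}\,dz,$$
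where $\deg q<\deg p$ and the coefficients of $q$ are bounded by $\mathcal PB$. The part $h^-$ coming from roots of real part at most $-2\varepsilon/3$ is the integral over a rectangle. Take its right side on $\operatorname{Re}z=-\varepsilon/2$, and its other sides at distance at least $1$ from all roots. On this rectangle $|p|\ge(\varepsilon/6)^{n_0}$. Therefore $|h^-(t)|\le\mathcal Pe^{-\varepsilon t/2}B$.

Since $t\ge c\sigma(g)-C$, we obtain
$$|\Phi_Q-\Phi_\alpha^+|(g)\le\mathcal P\,\Xi(g)e^{(C\delta-c\varepsilon/2)\sigma(g)}\mathcal N.$$
Now take $\kappa$ small. ∎

For admissible $\Phi$, put
$$\beta(\Phi)=\sum_\alpha\|e^{-\delta\sigma}\Phi_\alpha^+\|_{L^2(\mathfrak S_\alpha)},\qquad I(T)=\|\Phi\|_{L^2(\sigma\le T)}.$$
Lemma 1 gives
$$\|e^{-\delta\sigma}\Phi\|_{L^2(\sigma>T)}\ll\beta(\Phi)+\mathcal Pe^{-4\delta T}\mathcal N(\Phi).\tag{4}$$
Consequently, for a suitable $\mathcal P$,
$$\mathcal N(\Phi)\ll I(T)+\beta(\Phi)\qquad\text{if }e^{\delta T}\ge\mathcal P.\tag{5}$$

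Let $\chi_T=\chi(\sigma-T)$, where $\chi:\mathbb R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Since $D$ is symmetric,
$$|\operatorname{Im}\Lambda|\,\|\chi_T\Phi\|\le\|(D-\Lambda)(\chi_T\Phi)\|=\|[D,\chi_T]\Phi\|.$$
By (F2), this implies
$$|\operatorname{Im}\Lambda|\,I(T)\le\mathcal P\|\Phi\|_{L^2(|\sigma-T|\le C)}.\tag{6}$$

Suppose $\operatorname{Im}\Lambda\ne0$ and put $\mathcal P_1=\mathcal P(1+|\operatorname{Im}\Lambda|^{-1})$. Then (4) and (6) give
$$\mathcal N(\Phi)\le\mathcal P_1e^{\delta T}\big(\beta(\Phi)+\mathcal P_1e^{-4\delta T}\mathcal N(\Phi)\big).$$
Taking $e^{\delta T}=2\mathcal P_1$ and absorbing the last term, we get
$$\mathcal N(\Phi)\le\mathcal P(1+|\operatorname{Im}\Lambda|^{-1})^2\beta(\Phi).\tag{7}$$

We apply these estimates to Eisenstein series. Put
$$\mathcal E_P(\lambda)^2=\sum_{\varphi\in\mathcal B_P(R)}\mathcal N(E(\varphi,\lambda))^2.$$
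Norms of intertwining operators are taken on $\mathcal H_P(R)$. A superscript $Q$ on a vector denotes its component orthogonal to $\mathfrak a_Q$.

**Lemma 2.** *Let $\kappa'$ be small enough. Let $\varphi\in\mathcal B_P(R)$, and let $\lambda$ be generic with $|\operatorname{Re}\lambda|\le\vartheta$ and $|\lambda|\ll V$. Then $E(\varphi,\lambda)$ is admissible. For $Q=Q_\alpha$,*
$$E(\varphi,\lambda)_\alpha^+=\sum_{w\in W(P;Q)}E^Q_{Q_w}(M(w,\lambda)\varphi,w\lambda).\tag{8}$$
*Moreover,*
$$\beta(E(\varphi,\lambda))\le\mathcal P\sum_{Q\ \mathrm{maximal}}\ \sum_{w\in W(P;Q)}\|M(w,\lambda)\|\;\mathcal E^{M_Q}_{Q_w\cap M_Q}\big((w\lambda)^Q\big).\tag{9}$$

*Proof.* First let $Q$ be arbitrary. The $w$-term of (2) has normalized $\mathfrak a_Q$-weights $w(\nu+\lambda)$, where $\nu$ is a normalized $\mathfrak a_{P_w}$-weight of $\varphi_{P_w}$. On $\mathfrak a_{P_w}$ write $\operatorname{Re}\nu=-\sum x_\gamma\gamma$, summing over the simple roots $\gamma$ of $M_P$ outside $M_{P_w}$. Evaluation on the fundamental coweights of $M_P$ shows that $x_\gamma\ge\varepsilon$.

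Each $w\gamma$ is a positive root outside $M_Q$, and $w^{-1}\mathfrak a_Q\subset\mathfrak a_{P_w}$. Hence $\operatorname{Re}w\nu\le0$ on the positive chamber of $\mathfrak a_Q$. The bound for an automorphic form in terms of its cuspidal exponents [MW, I.4.1] now gives
$$|E(\varphi,\lambda)|\ll_{\varphi,\lambda}\Xi\,\sigma^Ne^{|\operatorname{Re}\lambda|\sigma}$$
for some $N$. Thus $\mathcal N(E(\varphi,\lambda))<\infty$.

Now let $Q=Q_\alpha$. Then $w\gamma(Y_\alpha)\ge1$, so $\operatorname{Re}w\nu(Y_\alpha)\le-\varepsilon$ whenever $P_w\ne P$. If $P_w=P$, then $\nu=0$. For small $\kappa'$ we have $|\operatorname{Re}w\lambda(Y_\alpha)|<\varepsilon/3$. This proves admissibility and (8).

Write $g\in\mathfrak S_\alpha$ as $n\exp(Z)mk$, with $Z\in\mathfrak a_Q$ and $m\in M_Q(\mathbb A)^1$. We have $|H|^2=|H^Q|^2+|Z|^2$ and $|Z|\ge c|H|-C$. Hence
$$\sigma(g)\ge\sigma^{M_Q}(m)+c'|Z|-C.$$
Also,
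$$E^Q(g,\psi,\lambda)=e^{(\rho_Q+\lambda)(Z)}E^{M_Q}(m,\psi^k,\lambda^Q).\tag{10}$$
Take $\kappa'\le c'/2$. Integrating over $Z,m,k$, and using (F4) and Cauchy–Schwarz, gives (9). ∎

## 4. The first inequality of Theorem A

For $\varphi\in\mathcal B_P(R)$, the wave packet $\int_{|\lambda|\le V}a(\lambda)E(\varphi,\lambda)d\lambda$ has $m$-th Sobolev norm $O(V^m\|a\|_2)$. By (F2) and duality in $a$,
$$\int_{|\lambda|\le V}|E(g,\varphi,\lambda)|^2d\lambda\ll V^A\Xi(g)^2.$$
Integrating against $e^{-2\delta\sigma}$ and summing over $\varphi$ gives
$$\int_{\lambda\in i\mathfrak a_P^*,\ |\lambda|\le V}\mathcal E_P(\lambda)^2d\lambda\le\mathcal P.\tag{11}$$

Let $f'$ have transforms $1_{|\lambda|\le V}\Pi_R\hat f_P$, with profiles $u'_P$. Then
$$\|f-f'\|\le\|f-\Pi_Rf\|+V^{-1}\|f\|_1.$$
Apply Lemma 1 under the integral in the inversion formula for $f'$. By (11) and Cauchy–Schwarz,
$$|f'-f_\alpha^+|\le\mathcal P\,\Xi e^{-4\delta\sigma}\|f\|\quad\text{on }\mathfrak S_\alpha.$$
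Here, by (8) and (1), with $Q=Q_\alpha$ and fixed constants $c_{P,Q}$,
$$f_\alpha^+=\sum_{P\subset Q}c_{P,Q}\int E_P^Q(\hat f'_P(\lambda),\lambda)\,d\lambda.$$

Fix $Z\in\mathfrak a_Q$ and integrate first over $i\mathfrak a_Q^*$. Formula (10), the $L^2$-boundedness of wave packets on $M_Q$, and the Euclidean Plancherel theorem give
$$e^{-2\rho_Q(Z)}\int_K\int_{X^{M_Q}}|f_\alpha^+(\exp(Z)mk)|^2dm\,dk\ll\sum_{P\subset Q}\int_{\mathfrak a_P^Q}\|u'_P(Z+Z')\|^2dZ'.$$
On $\mathfrak S_\alpha\cap\{\sigma>T\}$ we have $\varpi_\alpha(Z)>cT$ once $T$ is large. Also $h_P(Z+Z')\ge\varpi_\alpha(Z)$. Integrating over $Z$ and summing over $\alpha$ yields
$$a_{f'}(T)\ll b_{f'}(cT)+(V/\varepsilon)^Ae^{-3\delta T}\|f\|.$$

Replacing $f'$ by $f$ changes either tail by $O(\|f-f'\|)$. The choice $V=Re^{\delta T/A}$ proves the first inequality for large $T$. For bounded $T$, both inequalities of Theorem A are trivial. ∎

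## 5. Eisenstein series in the closed positive chamber

We first show that poles are detected by (8).

**Lemma 3.** *Let $\lambda(z)=\lambda_1+zv$ be generic for small $z\ne0$, with $|\operatorname{Re}\lambda_1|<\vartheta$ and $(v,v)\ne0$. Let $\varphi\in\mathcal B_P(R)$. Suppose that $\Phi_z=z^nE(\varphi,\lambda(z))$ is holomorphic at $0$ and that $\beta(\Phi_z)\to0$. Then $\Phi_0=0$.*

*Proof.* By (5), $\mathcal N(\Phi_z)$ stays bounded. Thus $|\Phi_z|\ll\Xi e^{\delta\sigma}$ uniformly, by (3). Along a suitable sequence $z\to0$, each $(\Phi_z)_\alpha^+$ tends to zero almost everywhere on $\mathfrak S_\alpha$. Lemma 1 then gives $|\Phi_0|\ll\Xi e^{-4\delta\sigma}$.

By (F2), the derivatives satisfy the same bounds, so we may integrate by parts in $\langle D\Phi_z,\Phi_0\rangle$. The $D$-eigenvalue of $\Phi_z$ is a nonconstant polynomial in $z$. Hence $\langle\Phi_z,\Phi_0\rangle=0$ for small $z\ne0$. Dominated convergence gives $\|\Phi_0\|^2=0$. ∎

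**Proposition 4.** *Let $P$ be maximal. On $\mathcal H_P(R)$, the operator $M(s)$ is holomorphic for $0\le\operatorname{Re}s<\vartheta$, and*
$$\|M(s)\|\ll\Big(\frac{R+|s|}{\operatorname{Re}s}\Big)^A\qquad\text{for }0<\operatorname{Re}s\le\vartheta/2.$$

*Proof.* Let $P'=Q_{\alpha'}$ be the target of $M(s)$. Write $\varpi,\varpi'$ for the unit weights of $P,P'$. Take $\varphi\in\mathcal B_P(R)$, and put $\Phi=E(\varphi,s\varpi)$ and $\psi=M(s)\varphi$. Formula (8) reads
$$\Phi_\alpha^+=1_{Q_\alpha=P}\,\varphi_{s\varpi}+1_{Q_\alpha=P'}\,\psi_{-s\varpi'}.\tag{12}$$
In particular, $\beta(\Phi)\le\mathcal P(1+\|\psi\|)$.

*Holomorphy.* Suppose that $\Phi$ or $\psi$ has a pole at $s_0$, where $0<\operatorname{Re}s_0<\vartheta$. Let $n\ge1$ be the larger of the two orders. Let $\Phi_0,\psi_0$ be the values at $s_0$ of $(s-s_0)^n\Phi$ and $(s-s_0)^n\psi$.

By (5), $\mathcal N((s-s_0)^n\Phi)$ is bounded near $s_0$. Passing to the limit in Lemma 1 gives
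$$|\Phi_0-1_{\alpha=\alpha'}(\psi_0)_{-s_0\varpi'}|\ll\Xi e^{-4\delta\sigma}\quad\text{on }\mathfrak S_\alpha.\tag{13}$$
Since $\operatorname{Re}s_0>0$, the form $\Phi_0$ is square-integrable. If it is nonzero, its eigenvalue $\Lambda_\varphi-s_0^2$ is real. Then $s_0$ is real, and that eigenvalue is less than $R^2$. So in all cases $\Phi_0\in\mathcal H_G(R)$.

By the definition of $\varepsilon$, the form $\Phi_0$ is admissible and all $(\Phi_0)_\alpha^+$ vanish. Lemma 1 and (13) now give
$$|(\psi_0)_{-s_0\varpi'}|\ll\Xi e^{-4\delta\sigma}\quad\text{on }\mathfrak S_{\alpha'}.$$
Follow the rays $\exp(tY_{\alpha'})g$ as $t\to\infty$. Since $\operatorname{Re}s_0<4\delta$, this bound forces $\psi_0=0$. Lemma 3 then gives $\Phi_0=0$, contradicting the choice of $n$.

*The bound.* Let $s=x+iy$ be generic, with $0<x<\vartheta$ and $y\ne0$. Put $V=R+|s|$ and $\mathcal N=\mathcal N(\Phi)$.

First we recover $\psi$ from $\Phi$. Apply Lemma 1 on $M_{P'}$ to the basis of its discrete spectrum, and use (F4). If $e^{\delta T}\ge\mathcal P$ for a suitable $\mathcal P$, then at least half the mass of $\psi$ lies in $\sigma^{M_{P'}}\le cT$. Here $c$ is fixed so small that the region
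$$\sigma^{M_{P'}}\le cT,\qquad T\le\varpi'(H)\le T+1$$
is covered by $\mathfrak S_{\alpha'}\cap\{T-C\le\sigma\le2T\}$. Integrating Lemma 1 over this region and using (12), we get
$$e^{-xT}\|\psi\|\ll I(2T)+e^{xT}+\mathcal Pe^{-3\delta T}\mathcal N.$$
By (5), $\mathcal N\ll I(2T)+\mathcal P(1+\|\psi\|)$. Since $x\le\delta$, we can absorb the resulting multiple of $\|\psi\|$ by taking $e^{\delta T}$ equal to a large enough $\mathcal P$. So there is a $T_1$ with
$$e^{\delta T_1}\le\mathcal P,\qquad\|\psi\|+\mathcal N\le\mathcal P(1+I(T_1)).\tag{14}$$

Next, Lemma 1, (12) and (F1) give, for every $T$,
$$\|\Phi\|_{L^2(|\sigma-T|\le C)}\ll x^{-1/2}\big(e^{xT}+e^{-cxT}\|\psi\|\big)+\mathcal Pe^{-3\delta T}\mathcal N.$$
Combine this with (6) and (14), noting that $|\operatorname{Im}\Lambda|=2x|y|$. For $T\ge T_1$ we obtain
$$\|\psi\|+\mathcal N\le B\big(e^{xT}+e^{-cxT}(\|\psi\|+\mathcal N)\big),\qquad B=\mathcal Px^{-3/2}(1+|y|^{-1}).$$
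Take $T=T_1+(cx)^{-1}\log(2B)$. The last term is then absorbed, and $e^{xT}\le\mathcal P(2B)^{1/c}$. Summing over the basis and using $x\le\varepsilon$, we find
$$\|M(s)\|\ll(V/x)^A(1+|y|^{-1})^A.$$

Finally, $\log\|M(s)\|$ is subharmonic. The mean of $\log(1+|y|^{-1})$ over any disc of radius $x/2$ is at most $\log(C/x)$. Averaging over the disc of that radius centred at $s$ proves the proposition. ∎

Call $\mu\in\mathfrak a_P^*$ *dominant* if it lies in the closed positive chamber.

**Proposition 5.** *Let $P$ be arbitrary.*

1. *Suppose $\operatorname{Re}\lambda_0$ is dominant and $|\operatorname{Re}\lambda_0|<\vartheta$. Then $E(\varphi,\lambda)$ is holomorphic at $\lambda_0$ for all $\varphi\in\mathcal H_P(R)$, and $\mathcal E_P$ is bounded near $\lambda_0$.*
2. *For each dominant $\mu$ there are $c_\mu,A>0$ such that, for $0<x\le c_\mu\varepsilon$ and $V\ge R$,*
$$\int_{\lambda\in i\mathfrak a_P^*,\ |\lambda|\le V}\mathcal E_P(\lambda+x\mu)^2d\lambda\ll_\mu(V/x)^A.$$

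*Proof.* We use induction on the semisimple $F$-rank. Rank zero is trivial. If $\mu$ is dominant and $w\in W(P;Q)$, then $(w\mu)^Q$ is dominant for $M_Q$, because $w^{-1}$ sends the simple roots of $M_Q$ to positive roots.

(1) By Proposition 4 and the factorization in (F5), each $M(w,\lambda)$ is holomorphic at $\lambda_0$. By (9) and induction, $\beta(E(\varphi,\lambda))$ is bounded for generic $\lambda$ near $\lambda_0$ and $\varphi\in\mathcal B_P(R)$.

If $E(\varphi,\lambda)$ were singular at $\lambda_0$, it would have a pole on a generic line through a nearby point of a polar hyperplane. This contradicts Lemma 3. Local boundedness of $\mathcal E_P$ now follows from (5) and Fatou's lemma.

(2) For $\mu=0$ this is (11). Otherwise, let $z=x+iy$ and let $\lambda'$ range over the ball of radius $V$ in $i\mu^\perp$. Define
$$G_1(z)=\int\mathcal E_P(\lambda'+z\mu)^2d\lambda',\qquad G_2(z)=\int\sum_\varphi\beta(E(\varphi,\lambda'+z\mu))^2d\lambda'.$$
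At $\lambda'+z\mu$ we have $|\operatorname{Im}\Lambda|=2x|y||\mu|^2$. So for almost all $z$ with $|y|\ll V$ and $x/\varepsilon$ positive and small, (7) gives
$$G_1(z)\ll(V/x)^A(1+|y|^{-1})^4G_2(z).$$

In each rank-one factor of $M(w,\lambda'+z\mu)$, the real part of the parameter is either zero or a fixed positive multiple of $x$. By unitarity or Proposition 4, the factor has norm $O((V/x)^A)$. Hence (9) and induction give
$$\int_{|y|\ll V}G_2(x+iy)\,dy\ll(V/x)^A.$$

By part (1), $G_1$ is a locally bounded integral of squared moduli of holomorphic functions. Therefore $\log G_1$ is subharmonic. Average it over the disc $|z'-z|\le x/2$, treat the factor involving $y$ as in Proposition 4, and apply Jensen's inequality. This gives
$$G_1(z)\ll(V/x)^A\iint_{|z'-z|\le x/2}G_2(z')\,dx'dy'.$$
Integration over $y$ finishes the proof. ∎

## 6. The second inequality, and Theorem B

Let $f_1=\chi_{c_0T}f$, where $c_0>0$ will be chosen below. Then
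$$\|f-f_1\|\le a_f(c_0T),\qquad\|f_1\|_m\ll\|f\|_m\quad(m\text{ even}).$$
Consequently,
$$b_f(T)\ll\|f-\Pi_Rf\|+a_f(c_0T)+b_{\Pi_Rf_1}(T).\tag{15}$$

Fix $P\subset Q_\alpha$ and put $\varpi=\varpi_\alpha$. Let $\hat v$ and $v$ be the transform and profile of $\Pi_Rf_1$ at $P$. Since $f_1$ has compact support, the formula
$$\hat v(\lambda)=\sum_{\varphi\in\mathcal B_P(R)}\langle f_1,E(\varphi,-\bar\lambda)\rangle\varphi$$
continues $\hat v$ meromorphically. By Proposition 5(1), it is holomorphic on $i\mathfrak a_P^*-x\varpi$ for $0\le x\le x_0$. Here $x_0=c_1\varepsilon$, with $c_1>0$ small and fixed.

Move $(D+2)^{m/2}$ onto $f_1$. For imaginary $\lambda$ this gives
$$\|\hat v(\lambda-x\varpi)\|\ll e^{\delta c_0T}(1+|\lambda|)^{-m}\|f\|_m\,\mathcal E_P(\lambda+x\varpi).$$
Fix a sufficiently large even $m$. Proposition 5(2) and a dyadic sum give
$$\|\hat v(\,\cdot-x\varpi)\|_{L^2}\ll(R/x)^Ae^{\delta c_0T}\|f\|_m,\qquad0<x\le x_0.\tag{16}$$

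By the Paley–Wiener theorem for a strip, there is a single function $\tilde v$ such that $\hat v(\,\cdot-x\varpi)$ is the Fourier transform of $e^{x\varpi}\tilde v$ for all $0<x<x_0$. Taking $x=1/t$ in (16) shows that $\|\tilde v\|_{L^2(|Z|\le t)}$ grows at most polynomially. Hence $e^{x\varpi}\tilde v\to\tilde v$ as tempered distributions when $x\to0$. On the other hand, $\hat v(\,\cdot-x\varpi)\to\hat v$ locally uniformly. Thus $\tilde v=v$.

Taking $x=x_0/2$ in (16), we obtain
$$\|v\|_{L^2(\varpi>T)}\ll(R/\varepsilon)^Ae^{(\kappa c_0-c_1/2)\varepsilon T}\|f\|_m.$$
Choose $c_0$ with $\kappa c_0\le c_1/4$. Sum over $P$ and $\alpha$, and insert the result in (15). This completes the proof of Theorem A. ∎

**Proof of Theorem B.** Let $f$ be a smooth vector. Integration by parts, justified by the cutoffs $\chi_T$, gives
$$\|\sigma^N\Theta f\|^2\ll\|\sigma^{2N}f\|\,\|f\|_{2\deg\Theta}.$$
So $f\in\mathcal C$ exactly when $a_f(T)$ decreases faster than every power of $T$. Likewise, $f\in\mathcal S^+$ exactly when $b_f(T)$ does. Part 1 now follows directly from Theorem A.

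For part 3, take $R=2T^{1/(2a)}$. Then $\varepsilon(R)T\gg T^{1/2}$. Also $\|f-\Pi_Rf\|\le R^{-k}\|f\|_k$ for every $k$. Thus $\mathrm{Err}$ is rapidly decreasing.

For part 2, run §4 with a basis of the cuspidal subspace of $\mathcal H_P(R)$. For cuspidal $\varphi$, the terms of (2) with $P_w\ne P$ vanish. Those terms were the only place in §§3–4 where the definition of $\varepsilon$ was used. So the first inequality of Theorem A holds for $f$ with $\varepsilon=1$. Take $R=2T$. ∎

## 7. Proof of Theorem C

Condition (Gap) passes to Levi subgroups. By Theorem B, we have to compare $\mathcal S^+$ with $\mathcal S$.

**Sufficiency of (W).** First we bound all derivatives of $M(s)$. Fix $s_0\in i\mathbb R$, and put $V=R+|s_0|$ and $r=\vartheta/2$. Let $A$ be an integer for which Proposition 4 holds. On the half-disc $|s-s_0|\le r$, $\operatorname{Re}s\ge0$, consider
$$\Big(1+\frac{(s-s_0)^2}{r^2}\Big)^A\,\frac{M(s)-M(s_0)}{s-s_0}.$$
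On the diameter, (W) bounds this function by a polynomial in $V$. On the arc, the first factor has modulus $(2\operatorname{Re}s/r)^A$, so Proposition 4 and (Gap) give a polynomial bound there too.

By the maximum principle, $\|M(s)-M(s_0)\|\le1/2$ whenever $\operatorname{Re}s\ge0$ and $|s-s_0|\le cV^{-A'}$. Unitarity on the axis gives $M(-\bar s)=(M(s)^*)^{-1}$. Hence $M$ is holomorphic and bounded by $2$ on the full disc of that radius. Cauchy's estimates and the factorization in (F5) now show that every derivative of order $k$ satisfies
$$\|\partial^kM(w,\lambda)\|\ll_k(R+|\lambda|)^{A_k},\qquad\lambda\in i\mathfrak a_P^*.\tag{17}$$

Let $f\in\mathcal S^+$. Choose a smooth radial cutoff $0\le\phi\le1$ with compact support, equal to $1$ near $0$. Let $f'$ have transforms $\phi(\lambda/R)\Pi_R\hat f_P(\lambda)$. Then $\|f-f'\|\ll_jR^{-j}\|f\|_j$ for every $j$.

For $w\in W(\mathfrak a_P,\mathfrak a_{P'})$, relation (1) gives $u'_P=\mathcal K*(u_{P'}\circ w)$. Here $\mathcal K$ is the inverse Fourier transform of $\phi(\lambda/R)\Pi_RM(w^{-1},w\lambda)$. This convolution has $L^2$-operator norm at most $1$. By (17), after enlarging $A_k$,
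$$\int_{|Z|>t}\|\mathcal K(Z)\|\,dZ\ll_kR^{A_k}t^{-k}.$$

As $P'$ and $w$ vary, the closed chambers $w^{-1}\overline{\mathfrak a_{P'}^+}$ cover $\mathfrak a_P$. On each of them, $h_{P'}(wZ)\ge2c|Z|$. Since $h_{P'}$ is $1$-Lipschitz, the points of this chamber with $|Z|>T$ lie at distance at least $cT$ from $\{h_{P'}\circ w\le cT\}$. Splitting $u_{P'}\circ w$ along that set gives
$$\|u_P\|_{L^2(|Z|>T)}\ll b_f(cT)+R^{A_k}T^{-k}\|f\|+R^{-j}\|f\|_j.$$
Take $R=2T^{k/(2A_k)}$ and $j\ge A_k$. The right side is then $O(T^{-k/2})$. Since $k$ is arbitrary, $f\in\mathcal S$. The same argument applies to every Levi subgroup.

**Necessity of (W).** We may take $L=G$ and assume $\mathcal S^+=\mathcal S$. Use the notation of Proposition 4. For a unit vector $\varphi\in\mathcal H_P(R)$ and $s_0\in i\mathbb R$, define
$$\hat f_P(s\varpi)=e^{(s-s_0)^2}\varphi,\qquad\hat f_{P'}(-s\varpi')=e^{(s-s_0)^2}M(s)\varphi.$$
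If $P=P'$, add the two functions. Set all other components equal to zero. This family satisfies (1), and $\|f\|_j\ll_j(R+|s_0|)^j$.

The first function has a Gaussian profile. For the second, shift the contour to $\operatorname{Re}s=\vartheta/2$. By Proposition 4 and (Gap), its profile is
$$O\big((R+|s_0|)^Ae^{-\vartheta\varpi'(Z)/2}\big).$$
So every $\mathcal S^+$-seminorm of $f$ is polynomially bounded in $R+|s_0|$. By the closed graph theorem, so is every $\mathcal S$-seminorm.

In particular, the derivative of $e^{(s-s_0)^2}M(s)\varphi$ at $s_0$ is polynomially bounded. This derivative equals $M'(s_0)\varphi$, which proves (W). ∎

## 8. Proof of Theorem D

**The gap.** Every exponent of an automorphic form is the value of a cuspidal exponent on some $Y_\alpha$. Suppose that the cuspidal exponents of all square-integrable forms have half-integral real parts in the standard coordinates. Then the negative numbers $\operatorname{Re}\xi$ lie in a fixed discrete subgroup of $\mathbb Q$, so $\varepsilon(R)\gg1$.

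For $GL_n$, half-integrality follows from [MW2]. Every discrete representation is a Speh representation $\operatorname{Speh}(\tau,d)$, with $\tau$ unitary cuspidal. Its cuspidal support consists of the $\tau|\cdot|^j$ for $j=\frac{1-d}2,\dots,\frac{d-1}2$.

For the groups in D(2), Arthur [Ar, Theorem 1.5.2] attaches to each discrete representation $\pi$ an isobaric sum of Speh representations, compatibly with almost all Satake parameters. Let $\pi$ have cuspidal support
$$\tau_1|\cdot|^{x_1}\otimes\dots\otimes\tau_k|\cdot|^{x_k}\otimes\pi_0,$$
with the $\tau_i$ unitary and the $x_i$ real. Apply Arthur's theorem to both $\pi$ and $\pi_0$. By the uniqueness of isobaric decompositions [JS, Theorem 4.4], each $\tau_i|\cdot|^{x_i}$ occurs in the cuspidal support of a Speh representation. Thus $x_i\in\frac12\mathbb Z$.

All Levi subgroups are products of groups of these types. So (Gap) holds in both cases, and Theorem B gives D(2).

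**Condition (W) for $GL_n$.** This step uses the same arithmetic inputs as [L2, Ch, Bo]. We include the short argument.

It suffices to consider $M_P=GL_{n_1}\times GL_{n_2}$, with $J$ a principal congruence subgroup. Let $\pi_1\otimes\pi_2$ contribute to $\mathcal H_P(R)$, and write $\pi_i=\operatorname{Speh}(\tau_i,d_i)$. The finite conductors of the $\tau_i$ are bounded in terms of $J$; see [MS]. Their archimedean parameters are $O(R^A)$, by the bound on infinitesimal characters obtained from (3). Put $V=R+|t|$.

Up to a fixed unitary identification and a constant rescaling of $s$,
$$M(s)=r(s)\bigotimes_v\mathcal R_v(s),\qquad r(s)=\frac{L(s,\pi_1\times\tilde\pi_2)}{\epsilon(s,\pi_1\times\tilde\pi_2)\,L(1+s,\pi_1\times\tilde\pi_2)}.$$
The $L$-functions are completed. The normalized operators $\mathcal R_v(it)$ are unitary. Outside a fixed finite set of places, they are constant on spherical vectors.

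Müller and Speh [MS, Proposition 0.2] bound the derivatives of $\mathcal R_v(it)$ uniformly over the discrete spectrum. At a finite place, their bound is a constant depending on the level. At an infinite place, it is polynomial in the highest weight of the $K_v$-type, which here is $O(R)$. It remains to bound $r'(it)$.

Put $L(s)=L(s,\tau_1\times\tilde\tau_2)$. The product formula for Speh representations telescopes to
$$\frac{L(s,\pi_1\times\tilde\pi_2)}{L(1+s,\pi_1\times\tilde\pi_2)}=\prod_d\frac{L(s-\frac{d-1}2)}{L(s+\frac{d+1}2)},$$
where $d=|d_1-d_2|+1,\ |d_1-d_2|+3,\ \dots,\ d_1+d_2-1$. Applying the functional equation to the numerators gives, for $t\ne0$,
$$|r'(it)|\ll1+\sum_d\Big|\operatorname{Re}\frac{L'}L\Big(\frac{d+1}2+it\Big)\Big|.\tag{18}$$

Let $q$ be the conductor of $L(s)$. Put $e=1$ if $\tau_1\simeq\tau_2$, and $e=0$ otherwise. The function $\xi(s)=(s(s-1))^eq^{s/2}L(s)$ is entire of order one. Hadamard factorization [IK, Theorem 5.6] gives
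$$\operatorname{Re}\frac{\xi'}\xi(s)=\sum_\varrho\operatorname{Re}\frac1{s-\varrho},$$
where the zeros $\varrho$ lie in the critical strip.

Brumley's zero-free region ([Br] and [L2, Appendix]) has width at least a fixed negative power of the analytic conductor. Thus $1-\operatorname{Re}\varrho\gg(R+|\operatorname{Im}\varrho|)^{-A}$. For $1\le x\le n$, termwise comparison gives
$$0\le\operatorname{Re}\frac{\xi'}\xi(x+it)\ll V^{2A}\operatorname{Re}\frac{\xi'}\xi(3+it)\ll V^{2A}\log V.$$
The last step uses the Euler product and Stirling's formula.

At the points in (18), the factor $(s(s-1))^eq^{s/2}$ contributes $O(1)$ to the real part of the logarithmic derivative. For $d=1$, this is because $1/(s-1)$ is purely imaginary there. Hence $r'(it)$ is polynomially bounded, also at $t=0$ by continuity.

This proves (W). Theorem C now gives D(1). ∎

## References

- [Ar] J. Arthur, *The Endoscopic Classification of Representations*, AMS Colloq. Publ. 61, 2013.
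- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [Be] J. Bernstein, *On the support of Plancherel measure*, J. Geom. Phys. 5 (1988).
- [BL] J. Bernstein, E. Lapid, *On the meromorphic continuation of Eisenstein series*, J. Amer. Math. Soc. 37 (2024).
- [Bo] P. Boisseau, *The fine spectral expansion of the Rankin–Selberg period*, arXiv:2601.02542.
- [Br] F. Brumley, *Effective multiplicity one on $GL_N$ and narrow zero-free regions for Rankin–Selberg L-functions*, Amer. J. Math. 128 (2006).
- [Ch] P.-H. Chaudouard, *A spectral expansion for the symmetric space $GL_n(E)/GL_n(F)$*, arXiv:2204.06069.
- [De] P. Delorme, *On the spectral theorem of Langlands*, Adv. Math. 426 (2023), 109107.
- [Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ENS 31 (1998).
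- [HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic forms II*, Amer. J. Math. 103 (1981).
- [La] R. P. Langlands, *On the Functional Equations Satisfied by Eisenstein Series*, Lecture Notes in Math. 544, 1976.
- [L1] E. Lapid, *On Arthur's asymptotic inner product formula of truncated Eisenstein series*, Clay Math. Proc. 13, 2011.
- [L2] E. Lapid, *On the Harish-Chandra Schwartz space of $G(F)\backslash G(\mathbb A)$*, with an appendix by F. Brumley, in *Automorphic Representations and L-functions*, Tata Institute, 2013, 335–377.
- [LP] P. Lax, R. Phillips, *Scattering Theory for Automorphic Functions*, Princeton, 1976.
- [MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge, 1995.
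- [MW2] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. ENS 22 (1989).
- [Mü] W. Müller, *The trace class conjecture in the theory of automorphic forms II*, Geom. Funct. Anal. 8 (1998).
- [MS] W. Müller, B. Speh, *Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$*, with an appendix by E. Lapid, Geom. Funct. Anal. 14 (2004).
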